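\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}

\begin{document}
\title{Tangencies of circles and lines on a quadric threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $n$ circles in the real plane have $O(n^{10/7+\eps})$
points of tangency. This lowers the exponent $3/2$ in Wolff's tangency
counting problem, with no assumption on the position of the circles.
The result follows from the same bound for the number of lines on a smooth
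real quadric threefold which join two of $n$ given points. As a further
application, we bound the number of real tacnodes of an arrangement of real
conics having double contact with a fixed conic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_1,\dots,\Gamma_n$ be distinct smooth real curves on a surface.
By a \textit{tangency} we mean a real point together with a tangent
direction which is shared there by at least two of the curves. If no three
curves are mutually tangent at one point, then every tangency belongs to
exactly one pair of curves. The \textit{tangency counting problem} of Wolff
\cite{wolff} asks how many tangencies $n$ circles in the plane can have.

Several different methods have led to the same exponent in this problem.
Wolff obtained $O(n^{3/2+\eps})$, when no three circles are mutually tangent
at one point, from the cell decompositions of Clarkson, Edelsbrunner, Guibas,
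Sharir and Welzl \cite{cegsw}; Agarwal et al.\ \cite{lenses} and Marcus and
Tardos \cite{marcus-tardos} counted lenses, reaching $O(n^{3/2}\log n)$; and
Ellenberg, Solymosi and Zahl \cite{esz} proved $O(n^{3/2})$ for algebraic
curves of bounded degree by lifting them to space curves. The best known
examples have order $n^{4/3}$. Recently, Maldague and Ortiz
\cite{maldague-ortiz} used decoupling to prove $O(n^{25/18+\eps})$ under the
metric assumption that the circles are well spaced. To our knowledge, no
exponent below $3/2$ was known for arbitrary circles, although Zahl
\cite{zahl} went below $3/2$ in the related problem of unit distances in
$\bR^3$.

Wolff's interest in the problem came from Kakeya type questions for circles.
It also belongs to the study of singular plane curves, since a simple
tangency is a tacnode of $\Gamma_1+\dots+\Gamma_n$. The number of tacnodes of
an arrangement of conics was studied by Megyesi and Szab\'o
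\cite{megyesi-szabo}.

In this paper, we show that $3/2$ is not the true exponent: any $n$ circles
have
\[ O(n^{10/7+\eps}) \]
tangencies, for every $\eps>0$ (Corollary~\ref{cor. circles}). By Lie's sphere
geometry, this is a consequence of our main theorem, which counts lines on a
real quadric threefold (Theorem~\ref{thm. main}). We do not determine the true
exponent, which now lies between $4/3$ and $10/7$.

The proof combines two decompositions. The first is the polynomial partition
of Guth and Katz \cite{guth-katz}, applied to the three-dimensional space of
curves as in the work \cite{kmss} on unit distances. Used alone, it gives the
exponent $3/2$. The second cuts the plane into vertical strips. Two curves
which touch a third one from the same side must cross between their points of
contact, a fact exploited in another way by Pach, Rubin and Tardos
\cite{prt}. As two of our curves cross at most twice, the curves of one cell
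fall into small groups in a typical strip. We find these groups from the
vertical order of the curves, much as cuttings are built from levels in
\cite{matousek}. The gain arises because the curves with a prescribed
tangency form a \textit{line} in the space of curves. A line meets few cells,
and so the strips can be added to the partition at almost no cost.

The sections are arranged in the following way.
Section~\ref{sec. graphs} states the main theorem and translates it into a
problem on bipartite graphs of parabolas. Section~\ref{sec. surface} treats
the graphs with one side on a surface of low degree.
Section~\ref{sec. splitting} contains the decomposition just described, and
Section~\ref{sec. exponent} solves the resulting recursion. The last section
gives the applications to circles and conics, and an example.

\section{Lines on a quadric threefold and contact graphs}\label{sec. graphs}

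Our goal up to Section~\ref{sec. exponent} is the theorem below.

\begin{Th}\label{thm. main}
For every $\eps>0$ there is a constant $A_\eps$ with the following property.
Let $Q\subset\bR\bP^4$ be a smooth quadric, and let $S$ be a set of $n$
points of $Q$. Then at most $A_\eps\,n^{10/7+\eps}$ lines contained in $Q$
pass through two or more points of $S$.
\end{Th}

Let $V\cong\bR^3$ be the space of real polynomials in $x$ of degree at most
two. The discriminant $\disc$ is a non-degenerate quadratic form on $V$. For
$p\in V$, we put
\[ \Sigma_p:=\{q\in V\otimes\bC\mid\disc(q-p)=0\}. \]
This is an irreducible quadric cone, and every line on it passes through its
vertex $p$.

\begin{Def}{\rm
\begin{enumerate}[\rm (i)]
\item A \textit{contact graph} $G=(C,P,E)$ consists of finite sets
$C,P\subset V$ and a set of edges $E\subset C\times P$ such that every
$e=(c,p)\in E$ satisfies
\[ c-p=\lambda(e)\,(x-u(e))^2,\qquad \lambda(e)>0,\quad u(e)\in\bR, \]
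and the numbers $u(e)$ are pairwise distinct. We regard $G$ as a bipartite
graph on disjoint copies of $C$ and $P$. Isolated vertices are allowed.
\item For real numbers $a,b>0$, we say that $G$ is \textit{of type $(a,b)$}
if $E\neq\emptyset$, $|E|\geq a|C|$ and $|E|\geq b|P|$.
\item We write $M(a,b)$ for the least number of edges of a contact graph of
type $(a,b)$, and put $M(a,b)=\infty$ if there is no such graph.
\end{enumerate}
}\end{Def}

The function $M$ is non-decreasing in each variable. Replacing $(C,P)$ by
$(-P,-C)$ and each edge $(c,p)$ by $(-p,-c)$ gives another contact graph, the
\textit{mirror} of $G$. In particular, $M(a,b)=M(b,a)$.

\begin{Lem}\label{lem. chart}
Let $\nu>0$ be the number of lines counted in Theorem~\ref{thm. main}. Then
$\nu\geq M(\nu/n,\nu/n)$.
\end{Lem}
\begin{proof}
As $Q$ contains a real line, it is defined by a form of signature $(3,2)$.
For each pair of the $\nu$ lines, fix a hyperplane containing both. Choose
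$\omega\in Q$ outside these hyperplanes, and such that its tangent hyperplane
$\omega^\perp$ contains no point of $S$ and no intersection point of two of
the lines. These conditions exclude only finitely many hyperplane sections of
$Q$. Take coordinates in which
\[ Q:\ X_0X_4=X_2^2-4X_1X_3,\qquad \omega=(0:0:0:0:1). \]
We identify $Q\setminus\omega^\perp=Q\cap\{X_0\neq0\}$ with $V$ by means of
$(X_1x^2+X_2x+X_3)/X_0$. Two points $c,p\in V$ span a line in $Q$ if and only
if $\disc(c-p)=0$.

Suppose that two of our lines are parallel in $V$. Then their points on
$\omega^\perp$ either coincide, or span a line through $\omega$. The choice of
$\omega$ excludes both cases. Hence the $\nu$ directions are distinct. After
acting by a general element of $\mathrm{SL}_2(\bR)$ on binary quadratic forms,
none of them is spanned by a constant. They are then spanned by polynomials
$(x-u)^2$ with distinct $u\in\bR$. On each line we choose one pair $(c,p)$ of
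points of $S$, ordered so that $c-p$ has positive leading coefficient. These
pairs form a contact graph with $C=P=S$ and $\nu$ edges.
\end{proof}

The next lemma is essentially the fact that the problem of Apollonius has at
most two solutions for oriented circles.

\begin{Lem}\label{lem. three}
Let $G=(C,P,E)$ be a contact graph, and let $v$ be a vertex.
\begin{enumerate}[\rm (i)]
\item A line contained in $\Sigma_v$ contains at most one neighbour of $v$.
\item If $v_1,v_2,v_3$ are distinct neighbours of $v$, then
$\Sigma_{v_1}\cap\Sigma_{v_2}\cap\Sigma_{v_3}$ is contained in a line, and
$v_1,v_2,v_3$ have at most two common neighbours.
\item $|E|\leq|C|^3+2|P|$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) The line passes through $v$. Two neighbours on it would therefore give
two edges with the same value of $u$.

(ii) A line through $v_1,v_2,v_3$ would meet $\Sigma_v$ in three points and so
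lie on it, contrary to (i). Thus $v_2-v_1$ and $v_3-v_1$ are linearly
independent. Since $\disc$ is non-degenerate, the differences of the equations
of the three cones define a line $\ell$. The common neighbours lie in
$\ell\cap\Sigma_{v_1}$. This set has at most two points unless
$\ell\subset\Sigma_{v_1}$, in which case (i) applies.

(iii) By (ii), we have
\[ |E|-2|P|=\sum_{p\in P}(\deg p-2)\leq\sum_{p\in P}\binom{\deg p}{3}
\leq2\binom{|C|}{3}, \]
where the degrees are taken in $G$.
\end{proof}

\begin{Lem}\label{lem. basic}
\begin{enumerate}[\rm (i)]
\item If $b\geq4$, then $M(a,b)\geq a^{3/2}/2$.
\item If $(C,P,E)$ is of type $(a,b)$ and $a\geq1$, then $M(a,b)\leq2a|C|$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Lemma~\ref{lem. three} (iii) gives $|E|\leq2|C|^3\leq2|E|^3/a^3$.

(ii) List the vertices of $P$ by decreasing degree, and keep the shortest
initial segment which carries at least $a|C|$ edges. It carries at most
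$a|C|+|C|$ edges, and its average degree is at least that of $P$. The
resulting graph is again of type $(a,b)$.
\end{proof}

\section{Contact graphs on an algebraic surface}\label{sec. surface}

Here we deal with the graphs for which a polynomial partition of $V$ is of no
use. In this section and the next, all constants implied by $O(\cdot)$ are
absolute. We denote the real zero set of a polynomial $f$ by $Z(f)$, and call
the connected components of its complement the \textit{cells} of $f$. We need
the following known results.

\begin{Th}\label{thm. tools}
Let $r\geq d\geq1$ be real numbers.
\begin{enumerate}[\rm (i)]
\item {\rm(\cite[Theorem~4.1]{guth-katz})} For a finite set $C\subset\bR^j$,
$j=2,3$, there is a non-zero polynomial of degree at most $d$ each of whose
cells contains $O(|C|/d^j)$ points of $C$.
\item {\rm(\cite{warren})} A non-zero polynomial of degree at most $d$ on
$\bR^2$ has $O(d^2)$ cells.
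\item {\rm(\cite{barone-basu})} If $f\neq0$ and $g$ are polynomials on $\bR^2$
of degrees at most $d$ and $r$, then $Z(f)\setminus Z(g)$ has $O(dr)$
connected components.
\end{enumerate}
\end{Th}

For a polynomial $f$ on $V$ and $p\in V$, we put
\[ f_p(u,\lambda):=f\bigl(p+\lambda(x-u)^2\bigr). \]
This is a polynomial on $\bR^2$ of degree at most $3\deg f$. It is zero if and
only if $f$ vanishes on $\Sigma_p$.

The following is a version of the incidence bound of Pach and Sharir
\cite{pach-sharir} in which we keep track of the degree of the surface.

\begin{Prop}\label{prop. surface}
There is an absolute constant $K_0$ with the following property. Let
$(C,P,E)$ be a contact graph of type $(a,b)$, and let $d\geq1$. Assume that
$C\subset Z(f)$ for a non-zero polynomial $f$ of degree at most $d$, and that
$a\geq K_0d$ and $b\geq K_0d^2$. Then
\[ K_0|E|\geq a^{3/2}b^2/d^2. \]
\end{Prop}
\begin{proof}
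Choose linear coordinates $z_1,z_2,z_3$ on $V$ such that the monomial
$z_3^{\deg f}$ occurs in $f$ and the projection to $(z_1,z_2)$ is injective on
$C$. Let $r\geq d$. By Theorem~\ref{thm. tools} (i), there is a non-zero
$g(z_1,z_2)$ of degree at most $r$ whose cells in $V$ contain $O(|C|/r^2)$
points of $C$ each. Every non-constant factor of $f$ involves $z_3$. Hence
$f=g=0$ defines a complex curve $W$, possibly empty, of degree at most $dr$.

We first count the edges $(c,p)$ with $c\in W$. For each such $c$, fix an
irreducible component $W_c$ of $W$ through $c$. Consider a vertex $p$ and a
component $W'$. If $W'\not\subset\Sigma_p$, then $W'$ contains at most
$2\deg W'$ neighbours of $p$ by B\'ezout's theorem. If $W'$ is a line on
$\Sigma_p$, it contains at most one by Lemma~\ref{lem. three} (i). These two
cases account for at most $2dr|P|$ edges. For the remaining edges,
$W_c\subset\Sigma_p$ and $W_c$ is not a line. By Lemma~\ref{lem. three} (ii),
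there are at most two of them for each $c$.

Next, $f$ vanishes on at most $d$ of the cones $\Sigma_p$. The corresponding
vertices $p$ carry at most $d|C|$ edges.

Every other edge $(c,p)$ gives a point $(u,\lambda)$ of
$Z(f_p)\setminus Z(g_p)$, where $f_p\neq0$. By Theorem~\ref{thm. tools} (iii),
these edges join a given $p$ to $O(dr)$ cells of $g$. We apply
Lemma~\ref{lem. three} (iii) in each cell and add up. Altogether,
\[ |E|\leq K_1\bigl(d|C|+dr|P|+|C|^3/r^4\bigr) \]
for an absolute constant $K_1$.

Take $K_0\geq3K_1$ and $r:=b/(3K_1d)\geq d$. Then each of the first two terms
contributes at most $|E|/3$, and so
\[ |E|\leq3K_1|C|^3/r^4\leq3K_1|E|^3/(a^3r^4). \]
This is the required inequality once $K_0$ is large enough.
\end{proof}

\section{Splitting of contact graphs}\label{sec. splitting}

We now split a contact graph into much smaller ones while keeping control of
the average degrees. The parameters $s$ and $t$ below are at our disposal, but
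which of the four alternatives holds depends on the graph.

\begin{Prop}\label{prop. split}
There is an absolute constant $K$ with the following property. Let
$G=(C,P,E)$ be a contact graph of type $(a,b)$, and put
$L:=1+\lceil\log_2|E|\rceil$ and $\Lambda:=KL^2$. Let $s,t\geq1$ satisfy
$\Lambda s^2t^2\leq\min\{a,b\}$. Then $K|E|$ is at least the minimum of
\[
s^2t^3\,M\Bigl(\frac{a}{\Lambda s},\frac{b}{\Lambda t^2}\Bigr),\qquad
s^3t^2\,M\Bigl(\frac{a}{\Lambda s^2},\frac{b}{\Lambda t}\Bigr),\qquad
\frac{a^{3/2}b^2}{t^2},\qquad \frac{a^2b^{3/2}}{s^2}.
\]
\end{Prop}
\begin{proof}
\textit{Step 1. Strips.}
Number the edges $0,1,\dots,|E|-1$ in increasing order of $u(e)$. A
\textit{block} is a non-empty set consisting of all edges with numbers in
$[i2^j,(i+1)2^j)$, for some $i\geq0$ and some level $0\leq j<L$. Two blocks
are nested or disjoint, and each edge lies in at most $L$ blocks. For a block
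$I$, let $\bar I\subset\bR$ be the convex hull of $u(I)$. Disjoint blocks give
disjoint closed intervals.

We give each vertex $v$ a threshold $h_v$, namely
\[ h_c:=\frac{|E|}{s|C|}\quad(c\in C),\qquad
h_p:=\frac{|E|}{t|P|}\quad(p\in P). \]
Both numbers are at least $1$. For an edge $e$ at $v$, let $I_v(e)$ be the
largest block which contains $e$ and contains at most $h_v$ edges at $v$. We
call these blocks the \textit{pieces} of $v$. They are pairwise disjoint, and
we denote their number by $k_v$.

If a piece of $v$ is not $E$, then the smallest strictly larger block contains
more than $h_v$ edges at $v$. Each level has at most $\deg(v)/h_v$ such
blocks, and each block has at most two maximal proper sub-blocks. Hence
$k_v\leq1+2L\deg(v)/h_v$, and
\begin{equation}\label{eq. pieces}
\sum_{c\in C}k_c\leq3Ls|C|,\qquad \sum_{p\in P}k_p\leq3Lt|P|.
\end{equation}

For $e=(c,p)$, the blocks $I_c(e)$ and $I_p(e)$ both contain $e$, so they are
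nested. Passing to the mirror and exchanging $(a,s)$ with $(b,t)$ does not
change the assertion. We may therefore assume that
\begin{equation}\label{eq. nested}
I_p(e)\subset I_c(e)
\end{equation}
holds for at least half of the edges.

\textit{Step 2. Cells.}
By Theorem~\ref{thm. tools} (i), there is a non-zero polynomial $f$ on $V$ of
degree at most $t$ whose cells contain at most $m$ points of $C$ each, where
$m$ is an absolute positive constant times $|C|/t^3$. Suppose that at least
$|E|/4$ edges have $c\in Z(f)$. They form a graph of type $(a/4,b/4)$ on
$C\cap Z(f)$ and $P$. For $K$ large, Proposition~\ref{prop. surface} with
$d=t$ then gives the third alternative.

Otherwise, at least $|E|/4$ edges $(c,p)$ satisfy (\ref{eq. nested}) and have
$c$ in a cell of $f$. We denote this cell by $\Omega(c)$ and consider only
these edges from now on. The pieces remain as in Step~1.

\textit{Step 3. Crossings.}
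Let $c\in C\setminus Z(f)$, and let $I$ be a piece of $c$. We denote by
$\chi(c,I)$ the number of $c'\in C\cap\Omega(c)$, $c'\neq c$, which agree with
$c$ at some point of $\bar I$. Distinct elements of $V$ agree at no more than
two points, so $\sum_I\chi(c,I)\leq2m$.

Put $\kappa:=16m/s$, and call $(c,I)$ \textit{good} if $\chi(c,I)\leq\kappa$.
For each $c$, at most $s/8$ pieces are not good. They carry at most $h_c$
edges at $c$ each, and thus at most $|E|/8$ edges as $c$ varies. After
removing these edges, we are left with a set $E'$ such that $|E'|\geq|E|/8$
and $(c,I_c(e))$ is good for every $e=(c,p)\in E'$.

\textit{Step 4. Stars.}
We divide the edges $e=(c,p)\in E'$ into classes according to the triple
$(p,\Omega(c),I_c(e))$, and call the classes \textit{stars}. We claim that
\begin{equation}\label{eq. stars}
\text{the number of stars is }O(L^2t^2|P|).
\end{equation}

Fix a vertex $p$ which has an edge in $E'$. Then $f_p\neq0$, and each such
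edge $e$ gives a point $(u(e),\lambda(e))$ of $\bR^2\setminus Z(f_p)$. This
open set has $O(t^2)$ components by Theorem~\ref{thm. tools} (ii). Remove from
it $k_p-1$ lines $u=\mathrm{const}$ which separate the intervals of the pieces
of $p$. Each line meets the open set in at most $3t+1$ open segments, and the
removal of one segment adds at most one component. Thus $O(t^2+tk_p)$
components remain.

The component containing $(u(e),\lambda(e))$ determines both $\Omega(c)$ and
$I_p(e)$. By (\ref{eq. nested}), there are then at most $L$ possibilities for
$I_c(e)$. Summing over $p$ and using (\ref{eq. pieces}), we obtain
(\ref{eq. stars}).

\textit{Step 5. Windows.}
Fix a cell $\Omega$ and a block $I$. Consider those $c\in C\cap\Omega$ for
which $I$ is a piece and $(c,I)$ is good. We list them in positions
$0,1,2,\dots$ by increasing value at the left endpoint $x_0$ of $\bar I$,
breaking ties arbitrarily.

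Let $e=(c,p)$ and $e'=(c',p)$ be two edges of a star $(p,\Omega,I)$, where $c$
precedes $c'$ in the list. The polynomial
\[ c-c'=\lambda(e)(x-u(e))^2-\lambda(e')(x-u(e'))^2 \]
is negative at $u(e)$ and positive at $u(e')$. Hence $c(x_1)=c'(x_1)$ for some
$x_1\in\bar I$. If $c''$ is listed between $c$ and $c'$, then
$c(x_0)\leq c''(x_0)\leq c'(x_0)$. By the intermediate value theorem, $c''$
agrees with $c$ or with $c'$ somewhere in $[x_0,x_1]$. As $(c,I)$ and $(c',I)$
are good, there are at most $2\kappa$ such $c''$. The positions of $c$ and
$c'$ therefore differ by at most $w:=\lfloor2\kappa\rfloor+1$.

A \textit{window} is the part of a list with positions in $[jw,(j+2)w)$, for
some integer $j\geq0$. We have shown that the vertices $c$ of any star lie in
a single window of its list, and we assign the star to one such window. Index
the non-empty windows of all the lists by $i$. The $i$-th window $C_i$ and the
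stars assigned to it form a contact graph $G_i=(C_i,P_i,E_i)$ with
$|C_i|\leq2w$. Each good pair $(c,I)$ occurs in at most two windows. By
(\ref{eq. pieces}) and (\ref{eq. stars}),
\[ \sum_i|E_i|\geq\frac{|E|}{8},\qquad \sum_i|C_i|\leq6Ls|C|,\qquad
\sum_i|P_i|=O(L^2t^2|P|). \]

\textit{Step 6. Choice of a window.}
Put $a':=a/(\Lambda s)\geq1$ and $b':=b/(\Lambda t^2)\geq1$. Since $a|C|$ and
$b|P|$ are at most $|E|$, we have $\sum_i(a'|C_i|+b'|P_i|)<|E|/8$ for $K$
large. Hence some $i$ satisfies
\[ |E_i|>a'|C_i|+b'|P_i|. \]
This $G_i$ is of type $(a',b')$. Moreover $|E_i|>|P_i|$, so some star has two
edges. Step~5 then provides a crossing, which shows that $\kappa\geq1$ and
$|C_i|\leq6\kappa$. By Lemma~\ref{lem. basic} (ii),
\[ M(a',b')\leq12a'\kappa=O\Bigl(\frac{a}{s}\cdot\frac{|C|}{st^3}\Bigr)
=O\Bigl(\frac{|E|}{s^2t^3}\Bigr). \]
The implied constant does not depend on $K\geq1$. For $K$ large, this is the
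first alternative.
\end{proof}

\section{The growth exponent of contact graphs}\label{sec. exponent}

To iterate Proposition~\ref{prop. split}, we pass to exponents. For
$\alpha,\beta>0$, put
\[ \varphi(\alpha,\beta):=\liminf_{N\to\infty}
\frac{\log M(N^\alpha,N^\beta)}{\log N},\qquad
F(\alpha,\beta):=\frac43(\alpha+\beta)+\frac23\sqrt{\alpha\beta}, \]
where $N$ runs over the real numbers.

\begin{Prop}\label{prop. exponent}
We have $\varphi\geq F$. In particular, $\varphi(1,1)\geq10/3$.
\end{Prop}
\begin{proof}
The function $\varphi$ is non-negative, non-decreasing in each variable, and
homogeneous of degree one. If it is infinite at one point, then it is infinite
everywhere, so we may assume that it is finite. It is then continuous: if both
arguments change by factors in $[1-\eta,1+\eta]$, so does the value.

Let $\sigma,\tau>0$ satisfy $2(\sigma+\tau)<\min\{\alpha,\beta\}$. Along a
sequence $N\to\infty$, take contact graphs of type $(N^\alpha,N^\beta)$ with
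$N^{\varphi(\alpha,\beta)+o(1)}$ edges. For these graphs $\Lambda=N^{o(1)}$,
and Proposition~\ref{prop. split} applies with $s=N^\sigma$ and $t=N^\tau$. By
the monotonicity of $M$ and the continuity of $\varphi$, we obtain
\begin{equation}\label{eq. recursion}
\varphi(\alpha,\beta)\geq\min\left\{
\begin{array}{l}
2\sigma+3\tau+\varphi(\alpha-\sigma,\beta-2\tau),\\[0.2em]
3\sigma+2\tau+\varphi(\alpha-2\sigma,\beta-\tau),\\[0.2em]
\frac32\alpha+2\beta-2\tau,\\[0.2em]
2\alpha+\frac32\beta-2\sigma
\end{array}\right\}.
\end{equation}

Suppose that $\rho:=\inf\varphi/F<1$. By homogeneity, the infimum may be taken
over the open segment $\alpha+\beta=1$. Lemma~\ref{lem. basic} (i) and the
symmetry of $M$ give $\varphi\geq\frac32\max\{\alpha,\beta\}$. Thus the lower
limit of $\varphi/F$ at both ends of the segment is at least $9/8$. The
infimum is therefore attained at some point $(\alpha,\beta)$ with
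$\alpha,\beta>0$, which we fix.

We take $\sigma=\eta\sqrt\alpha$ and $\tau=\eta\sqrt\beta$ with $\eta>0$ small.
The partial derivatives of $F$ are
$F_\alpha=\frac43+\frac13\sqrt{\beta/\alpha}$ and
$F_\beta=\frac43+\frac13\sqrt{\alpha/\beta}$, so that
\[ \sigma F_\alpha+2\tau F_\beta=2\sigma+3\tau,\qquad
2\sigma F_\alpha+\tau F_\beta=3\sigma+2\tau. \]
We have $\varphi\geq\rho F$ everywhere, with equality at $(\alpha,\beta)$. By
Taylor's formula, the first two terms in (\ref{eq. recursion}) are thus at
least
\[ \varphi(\alpha,\beta)+2(1-\rho)(\sigma+\tau)-O(\eta^2), \]
where the implied constant depends on $(\alpha,\beta)$. This exceeds
$\varphi(\alpha,\beta)$ for small $\eta$. Furthermore,
\[ \tfrac32\alpha+2\beta-F(\alpha,\beta)
=\tfrac16\bigl(\sqrt\alpha-2\sqrt\beta\bigr)^2\geq0, \]
and likewise with $\alpha$ and $\beta$ exchanged. Since
$F(\alpha,\beta)>\varphi(\alpha,\beta)$, the last two terms also exceed
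$\varphi(\alpha,\beta)$ for small $\eta$. This contradicts
(\ref{eq. recursion}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm. main}]
Let $\nu$ be the number of lines, and let $0<\eta<1$. By
Proposition~\ref{prop. exponent}, there is $N_0\geq1$, depending only on
$\eta$, such that $M(N,N)\geq N^{(10-\eta)/3}$ for $N\geq N_0$. If
$\nu\geq N_0n$, then Lemma~\ref{lem. chart} gives
$\nu\geq(\nu/n)^{(10-\eta)/3}$. In every case,
\[ \nu\leq\max\bigl\{N_0n,\ n^{(10-\eta)/(7-\eta)}\bigr\}. \]
It remains to choose $\eta$ small in terms of $\eps$.
\end{proof}

\section{Applications and an example}\label{sec. examples}

We return to curves. In this section, implied constants depend only on $\eps$.

\subsection{Circles}

The following reduction is the classical construction of Lie.

\begin{Th}\label{thm. sections}
Any $n$ distinct smooth real plane sections of a smooth quadric surface in
$\bR\bP^3$ have $O(n^{10/7+\eps})$ tangencies.
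\end{Th}
\begin{proof}
Let the surface be $B(X,X)=0$, where $B$ is a non-degenerate symmetric
bilinear form on $\bR^4$. Each section is cut out by a plane $v^\perp$ with
$B(v,v)=\pm1$. For $\eta=\pm1$, let $Q_\eta\subset\bR\bP^4$ be the smooth
quadric $B(X,X)=\eta Y^2$. To a section with $B(v,v)=\eta$ we attach the two
points $(\pm v:1)$ of $Q_\eta$.

Suppose that the sections given by $v$ and $v'$ are tangent at a real point
$z$. Their common tangent line is $v^\perp\cap v'^\perp$, and it lies in the
tangent plane $z^\perp$. Hence $v'=\theta v+\mu z$ with $\mu\neq0$. From
$B(v,z)=B(z,z)=0$ we get $B(v',v')=\theta^2B(v,v)$. Thus $\theta=\pm1$, and
both sections have the same sign $\eta$. The line through $(v:1)$ and
$(\theta v':1)$ lies in $Q_\eta$. It determines the tangency, because it meets
$Y=0$ only at $(z:0)$, and its $X$-coordinates span the orthogonal complement
of the tangent line. Now apply Theorem~\ref{thm. main} to $Q_1$ and $Q_{-1}$.
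\end{proof}

\begin{Cor}\label{cor. circles}
Any $n$ distinct circles in $\bR^2$ have $O(n^{10/7+\eps})$ tangencies. In
particular, if no three of them are mutually tangent at one point, then
$O(n^{10/7+\eps})$ pairs of them are tangent.
\end{Cor}
\begin{proof}
Stereographic projection turns the circles into plane sections of a sphere.
\end{proof}

\subsection{Conics with a common contact conic}

Let $\Delta$ be a smooth conic defined by a real quadratic form $\delta$. A
smooth real conic has \textit{double contact} with $\Delta$ if it is given by
$l^2=\delta$ or by $l^2=-\delta$, for a non-zero real linear form $l$. Such a
conic splits in the double cover branched along $\Delta$. This is the case of
type $(1,1)$ of the splitting studied by Bannai and Shirane
\cite{bannai-shirane}.

\begin{Cor}
Any $n$ distinct smooth real conics having double contact with $\Delta$ have
$O(n^{10/7+\eps})$ tangencies. In particular, their union has
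$O(n^{10/7+\eps})$ real tacnodes.
\end{Cor}
\begin{proof}
At most $2n$ tangencies lie on $\Delta$. Since we may replace $\delta$ by
$-\delta$, it suffices to count those with $\delta>0$. They involve only
conics $l^2=\delta$. On the quadric surface $w^2=\delta$, the pull-back of such
a conic is the union of the two smooth plane sections $w=\pm l$. The covering
is unramified outside $\Delta$, so every tangency with $\delta>0$ lifts to a
real tangency of these sections. We conclude by Theorem~\ref{thm. sections}.
\end{proof}

\subsection{A lower bound}

The standard grid of points and lines shows how far the exponent could still
be lowered (cf.\ \cite{wolff}).

\begin{Ex}{\rm
For integers $1\leq i,k\leq N$, $1\leq j\leq N^2$ and $1\leq h\leq3N^2$, put
\[ c_{i,j}:=2ix+i^2+j,\qquad p_{k,h}:=h-(x-k)^2. \]
Then $c_{i,j}-p_{k,h}=(x+i-k)^2+2ik+j-h$, which has discriminant zero exactly
when $h=2ik+j$. There are $N^4$ such pairs. They span distinct lines, since
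each of these lines contains only one polynomial with a given coefficient of
$x^2$. In the chart of Lemma~\ref{lem. chart}, we obtain $4N^3$ points of $Q$
and at least $N^4$ lines. Hence the exponent in Theorem~\ref{thm. main} cannot
be smaller than $4/3$.
}\end{Ex}

\begin{Rem}{\rm
The proof of Proposition~\ref{prop. split} uses the order of $\bR$ and the
fact that the curves form a three-dimensional family. We do not know whether
the exponent $3/2$ of \cite{esz} can be lowered for arbitrary arrangements of
real or complex conics.
}\end{Rem}

\end{document}
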